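\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\maF}{\mathcal F}
\newcommand{\maK}{\mathcal K}
\newcommand{\maT}{\mathcal T}
\newcommand{\maU}{\mathcal U}
\newcommand{\met}{\mathsf g}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Multiplicity one]{Multiplicity one for invariant Laplacians:
finite covers of generic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the eigenvalue multiplicities of the Laplacian on all
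finite covers of a generic closed hyperbolic surface of genus at least
four. On each Galois cover, every real eigenspace is an irreducible
representation of the deck group. Thus the generic irreducibility
problem of Guillemin and Yau has a positive answer for these covers
within the class of metrics of constant curvature, where only finitely
many parameters are available. No condition is imposed on the finite
group or on the degrees of its representations. As an application, we
obtain a converse of Sunada's theorem over a generic hyperbolic
surface. The proof pinches a separating geodesic. Its main step shows
that the algebraic relations among the Fourier coefficients of the
resolvent at a cusp are invariant under an infinite-dimensional space
of translations.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

Multiple eigenvalues are a basic difficulty in Spectral Geometry, in
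Quantum Mechanics, and in the theory of automorphic forms. Symmetries
produce them, and one expects that, generically, nothing else does.
Uhlenbeck \cite{U} proved that a generic metric has simple spectrum.
Guillemin and Yau \cite[Problem 42]{Yau} asked whether the eigenspaces
of a generic invariant metric are irreducible. Zelditch \cite{Z}
proved this for finite covers, provided that the degrees of the real
irreducible representations do not exceed the dimension of the
manifold. Morozov and Shelukhin \cite{MS} have recently settled the
case of all finite group actions.

In this paper, we prove {\em generic irreducibility for finite covers
when only hyperbolic metrics on the base are allowed.} The results
just quoted use perturbations supported in small open sets. These do
not preserve the curvature, and the results say nothing about the
finite-dimensional Teichm\"uller space. The closest results in
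constant curvature that we know are those of Hillairet and Judge on
triangles \cite{HJ1, HJ2}, which also follow analytic eigenvalue
branches to a degenerate limit. In the earlier deformation theory of
cusp forms \cite{PS, W2}, bounds on multiplicities enter as
hypotheses. Our proof needs no information on the multiplicities of
the limit surface.

\subsection{$G$-simple spectrum}
Let $\Sigma$ be a closed, connected, oriented surface of genus at
least two and let $\maT(\Sigma)$ be its Teichm\"uller space. A
surjection $\rho : \pi_1(\Sigma) \to G$ onto a finite group associates
to each $X \in \maT(\Sigma)$ a Galois cover $\widetilde X$. The group
$G$ acts on the eigenspaces of the non-negative Laplacian $\Delta$ of
$\widetilde X$.

\begin{definition}
We say that $\widetilde X$ has {\em $G$-simple spectrum} if each
eigenspace of $\Delta$ on real-valued functions is an irreducible real
$G$-module.
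\end{definition}

\subsection{Statement of the main result}

\begin{theorem}\label{thm.main}
Assume that $\Sigma$ has genus at least four. There is a meagre set
$\mathcal E \subset \maT(\Sigma)$ of measure zero such that, for $X
\notin \mathcal E$, every finite Galois cover of $X$ has $G$-simple
spectrum, $G$ being its deck group.
\end{theorem}

The theorem asserts both that the spectrum on each isotypical
component has the least possible multiplicity and that different real
isotypical components have no eigenvalue in common. We do not treat
genus two or three, nor actions with fixed points.

The idea of the proof is as follows. When a separating geodesic is
pinched, each half of the surface acts on the other one as a boundary
condition at a cusp. This boundary condition depends on finitely many
moduli, but it does so very transcendentally. A persistent
multiplicity imposes polynomial relations on it, and we show that
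these relations must then hold on an infinite-dimensional linear space
of boundary conditions. That space is large enough to split every
reducible eigenspace.

\subsection{Contents of the paper}
Section \ref{sec.prelim} collects facts on analytic families, on
summable functions, and on pinching. In Section \ref{sec.collar}, we
reduce the eigenvalue problem to a finite matrix and we exclude
constant eigenvalues. Section \ref{sec.response} contains the
transcendence statement and its consequences for the pinched surface.
We prove Theorem \ref{thm.main} in Section \ref{sec.applications},
which also contains two applications.

\section{Preliminaries}\label{sec.prelim}

A tilde always denotes the $G$-cover under consideration, which need
not be connected over a subsurface. We write $\lambda = s(1-s)$. A
real $\lambda \ge 0$ corresponds to $s \in [\frac12, 1] \cup (\frac12
+ i\RR_+)$.

\subsection{Analytic families}
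We call a complex $G$-module {\em degenerate} if it contains the
complexification of a direct sum of two irreducible real $G$-modules.
The equivariant maps between two given finite-dimensional modules
whose kernel is degenerate form an algebraic set, described by minors
of their restrictions to the isotypical components. It follows that
the equivariant endomorphisms having a degenerate eigenspace form an
algebraic cone.

\begin{lemma}\label{lem.dichotomy}
For a real-analytic family of $G$-invariant metrics on a closed
manifold, parametrized by an open interval, either the spectrum is
$G$-simple outside a countable set of parameters, or there is an
analytic eigenvalue branch whose complex eigenspace is degenerate for
all parameters.
\end{lemma}

\begin{proof}
The spectrum consists of countably many distinct analytic branches
with analytic eigenprojections \cite[Chapter VII]{K}. The isomorphism
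type of the range of such a projection is constant, and two distinct
branches meet at most countably often.
\end{proof}

\subsection{Summable functions}
Let $\Omega_\eta := \{0 < |\ell| < \eta,\ -\eta < \arg \ell < \pi +
\eta\}$. A Banach space valued function $f$ is called {\em summable}
if, for some $\eta > 0$, it is bounded and holomorphic on
$\Omega_\eta$ and there is a bounded holomorphic function $f^-$ on
$-\Omega_\eta$ such that $f - f^- = O(e^{-c/|\ell|})$ on the
intersection, with $c > 0$. By the Ramis--Sibuya theorem and Watson's
lemma \cite{B}, a summable function has an asymptotic power series at
$0$ on smaller sectors, and it vanishes if this series does. The class
is stable under composition with maps holomorphic near $f(0)$, and
under division by $\ell$ when $f(0) = 0$.

A function $H(\ell, t, s)$ is {\em admissible} at $s_0$ if it is a
summable function of $\ell$ with values in the bounded holomorphic
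functions on a polydisc centered at $(t,s) = (0, s_0)$. Fix an integer
$q \ge 1$ and put
\begin{equation*}
 t(\ell) := \exp(-2\pi^2/q\ell), \qquad \ell > 0.
\end{equation*}
Let $\maK$ be the ring of germs at $0^+$ of the functions $H(\ell,
\ell^{-d} t(\ell))$, where $d \ge 0$ is an integer and $H$ is
admissible and independent of $s$. A germ at $0^+$ of a complex-valued
real-analytic function is {\em tame} if it is algebraic over $\maK$.
The next lemma is an elementary instance of the comparison of
asymptotic scales used in \cite{Il}.

\begin{lemma}\label{lem.tame}
\begin{enumerate}
\item A non-zero $H$ defines a non-zero element of $\maK$. Every
non-zero tame germ is asymptotic to $c\, \ell^\alpha t(\ell)^\beta$,
with $c \ne 0$ and $\alpha, \beta \in \QQ$. The tame germs form a
field.
\item Suppose that $s(\ell) \to s_0$ and $H_0(\ell, t(\ell), s(\ell))
= 0$, where $H_0 \not\equiv 0$ is admissible. Then $H(\ell, t(\ell),
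s(\ell))$ is a root of a monic polynomial over $\maK$, for every
admissible $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first non-zero Taylor coefficient of $H$ in $t$ is asymptotic
to a monomial in $\ell$, and the remaining terms are exponentially
smaller. By the Newton polygon, each non-zero root of a polynomial
over $\maK$ is then asymptotic to one of finitely many monomials of
the stated form. A continuous root follows one of them. In particular,
a non-zero tame germ has no zeros near $0$.

(2) Divide $H_0$ by a power of $t$ so that $H_0(\ell, 0, s) = \ell^d
H_1(\ell, s)$ with $H_1(0, \cdot) \not\equiv 0$. The admissible
function $\ell^{-d} H_0(\ell, \ell^{d+1} t', s)$ has a fixed number of
zeros $s_j$ in a small disc around $s_0$, for small $(\ell, t')$. The
power sums of the values of $H$ at these zeros are contour integrals,
so they are admissible in $(\ell, t')$. Now take $t' = \ell^{-d-1}
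t(\ell)$.
\end{proof}

\subsection{Opening a pair of cusps}\label{ssec.opening}
Let $Y = Y_1 \sqcup Y_2$, where the $Y_i$ are connected, complete
hyperbolic surfaces of finite area, each with a distinguished cusp. In
Subsection \ref{ssec.constant} only, we allow one additional cusp. We
use coordinates $x \in \RR/\ZZ$ and $y \ge 1$ in each cusp, and we let
$K$ be the compact part of $Y$ bounded by the horocycles $y = y_0$.
Put
\begin{equation*}
 V_\ell(y) := \ell^2/\sin^2(\ell y) = y^{-2} + \ell^2/3 + \ldots
\end{equation*}
The metric $\met$ of $Y$ belongs to a family of hyperbolic metrics
$\met_\ell$ on $K$, analytic in $\ell^2$ near $0$ and locally in the
moduli of $Y$, which equal $V_\ell(y)(dx^2 + dy^2)$ in the
distinguished cusps and remain standard in the other cusp. Indeed, the
boundary traces define a submersion near a Fuchsian representation. We
can therefore deform the holonomy analytically so that it has trace
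$\pm 2\cosh(\ell/2)$ at the distinguished cusps, as the model metric
does, and then patch the developing maps \cite[I.1.7]{CEG}. We may
increase $y_0$ later without changing the family.

Extending the conformal structure of $\met_\ell$ by $dx^2 + dy^2$
gives a curve in the Teichm\"uller space of $Y$, parametrized by
$\ell^2$. By letting the moduli depend linearly on $\ell^2$, we
arrange that {\em this curve has zero velocity at $\ell = 0$.}

For small $\ell > 0$, we join the two distinguished boundary circles
by the collar $y_0 \le y \le \pi/\ell - y_0$, with the metric
$V_\ell(dx^2+dy^2)$. We obtain a hyperbolic surface $X_\ell$ with a
separating geodesic $\gamma$ of length $\ell$. Given a $G$-cover of
it, let $q$ be the degree of the components of $\widetilde\gamma$ over
$\gamma$. We use Fourier modes $e^{2\pi i n x/q}$ on each component
and write $\kappa := 2\pi|n|/q$.

The following result is due to Judge \cite{J}, after Wolpert
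\cite{W1}. We include a proof for our family.

\begin{lemma}\label{lem.limit}
If $X_\ell$ is closed, each analytic eigenvalue branch $\lambda(\ell)$
of $\widetilde X_\ell$ has a finite limit as $\ell \to 0$.
\end{lemma}

\begin{proof}
Put $\eps = \ell^2$ and $\sigma = \ell\cot \ell y$. The metric of the
collar is $d\sigma^2/(\eps+\sigma^2) + (\eps+\sigma^2)dx^2$. For a
normalized analytic eigenfunction $u$, the first variation formula
gives
\begin{equation*}
 d\lambda/d\eps \ge -I - C\lambda, \qquad
 I := \iint u_x^2 (\eps+\sigma^2)^{-2} d\sigma\, dx.
\end{equation*}
Wirtinger's inequality for $u_x$ on the circles of the collar, which
have geodesic curvature at most $1$, and Bochner's identity $\|\nabla^2
u\|^2 = \lambda^2 + \lambda$ give $I \le C(\lambda^2+\lambda)$. Also
$\eps I \le \lambda$, so $\eps\lambda e^{C\eps}$ is non-decreasing,
and $\eps\lambda$ has a limit.

Suppose that this limit is positive. We claim that $\eps I \le (1 -
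c/\log\lambda)\lambda$. Put $\theta = \pi/2 - \ell y$ and $\nu =
\kappa/\ell$. A mode $w$ with $n \ne 0$ satisfies $w'' + pw = 0$,
where $p = b + \lambda\tan^2\theta$ and $b = \lambda - \nu^2$. Since
$\eps/(\eps+\sigma^2) = \cos^2\theta$, it suffices to prove
\begin{equation}\label{eq.barrier}
 \nu^2 \int_{|\theta| \le 1/2} w^2 \le C \log\lambda
 \int_{|\theta| \le 1} (w'^2 + \nu^2\theta^2w^2).
\end{equation}
Note that $\lambda \le C\nu^2$. If $|b| \ge \eta\lambda$, with $\eta$
small and fixed, we multiply the equation by $w$ times a cut-off
function and integrate. Otherwise, put $\theta_0 = 2(|b|^{1/2} +
\lambda^{1/4})\lambda^{-1/2}$. On each of the two intervals $\theta_0
\le |\theta| \le 1$, we have $p \asymp \lambda\theta^2$ and $\int
(p'^2p^{-5/2} + |p''|p^{-3/2}) \le C$. By the Liouville--Green
estimate, $p^{1/2}w^2 + p^{-1/2}w'^2$ is constant there up to a
bounded factor. Let $H$ be its maximum. These intervals contribute at
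most $CH\lambda^{-1/2}\log\lambda$ to $\int w^2$. With $E = w'^2 +
pw^2$, we have
\begin{equation*}
 (\theta E + ww')' = 2w'^2 + \theta p'w^2, \qquad
 (\theta E - ww')' = (2p + \theta p')w^2.
\end{equation*}
Hence the integral of $w'^2 + (\lambda\theta^2 + |b|)w^2$ over
$[-\theta_0,\theta_0]$ is at most $C\theta_0^2\lambda^{1/2}H$. By the
uncertainty principle, it is at least $c\lambda\theta_0^2\int w^2$,
over the same interval. Since the integral on the right of
\eqref{eq.barrier} is at least $c\lambda^{1/2}H$, the claim follows.

The claim gives $d\log(\eps\lambda)/d\log\eps \ge c/|\log\eps|$, which
forces $\eps\lambda \to 0$. So the limit is zero. Now $d\log\lambda/
d\eps \ge -C(\lambda+1)$ gives first $\lambda = O(\eps^{-1/2})$, and
then shows that $\log\lambda + C\eps^{1/2}$ is non-decreasing.
\end{proof}

\section{The structure of eigenfunctions on the collar}\label{sec.collar}

Each Fourier mode of an eigenfunction satisfies $u'' = (\kappa^2 -
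\lambda V_\ell)u$. We let $\lambda$ vary in a bounded set and take
$y_0$ large. We write $W(u,v) = uv' - u'v$.

\subsection{The non-constant modes}
Let $n \ne 0$, let $\ell$ be small with $-\pi/6 < \arg\ell < 7\pi/6$,
and consider the ray from $y_0$ with argument $\frac12(\frac\pi2 -
\arg\ell)$. The real part of $y$ increases along this ray, and
$|V_\ell| \le C|y|^{-2}$ on it. The Volterra equation
\begin{equation*}
 j(y) = 1 - \lambda\int_y^\infty
 \frac{1 - e^{-2\kappa(z-y)}}{2\kappa}\, V_\ell(z) j(z)\, dz
\end{equation*}
thus gives a solution $J_n(y) = e^{-\kappa y}j(y)$, holomorphic in
$(\ell,\lambda)$, such that $j - 1$ and $j'$ are $O(1/y_0)$, uniformly
in $n$. Put $m_n := j'(y_0)/j(y_0)$.

\begin{lemma}\label{lem.summable}
The bounded sequence $m = (m_n)$ is a summable function of $\ell$,
locally uniformly in $\lambda$.
\end{lemma}

\begin{proof}
For $|\arg\ell| < \pi/6$, the solutions attached to $\ell$ and to
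$-\ell$ satisfy the same equation. The bounds for $j$ and $j'$ hold on
the parallel rays issuing from $[y_0, 1/|\ell|]$, since no pole of
$V_\ell$ lies near the region that they sweep out. Evaluating the
Wronskian of the two solutions at $1/|\ell|$ and at $y_0$ gives
$m_n(\ell) - m_n(-\ell) = O(e^{-2\kappa(1/|\ell| - y_0)})$. We can
therefore take $m^-(\ell) = m(-\ell)$.
\end{proof}

We rescale $J_n$ so that $J_n(y_0)$ equals its value at $\ell = 0$. A
second solution is $J_n(-y)$, obtained by continuing $J_n$ along the
upper half of the circle $|y| = y_0$. The real part of $y$ decreases
along this arc, so the Volterra equation with initial point $y_0$
shows that the bounds for $j$ and $j'$ persist. It also shows that the
Cauchy data of $j$ at $\pm y_0$ depend holomorphically on $(\ell^2, m,
\lambda)$, uniformly in $n$. On each side of the collar, we use the
coordinate $y$ of that side and write the $n$th mode as
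\begin{equation*}
 a^n J_n(y) + b^n J_n(-y).
\end{equation*}
For $\ell > 0$, the function $j$ has period $\pi/\ell$ in the upper
half-plane, by uniqueness. Therefore $J_n(\pi/\ell - y) =
t(\ell)^{|n|}J_n(-y)$. The modes on the two sides match across the
collar if, and only if,
\begin{equation}\label{eq.glue}
 b_1^n = t^{|n|}a_2^n, \qquad b_2^n = t^{|n|}a_1^n \qquad (n \ne 0)
\end{equation}
holds with $t = t(\ell)$.

\subsection{The constant modes}
Let $\chi_s(\theta) := (\sin\theta)^s\, {}_2F_1(\frac s2, \frac s2; s
+ \frac12; \sin^2\theta)$. Then $\varphi_s(y) := \ell^{-s}\chi_s(\ell
y) = y^s(1 + O(\ell^2y^2))$ solves the equation for $n = 0$ and is
holomorphic in $\ell^2$. Gauss' connection formula gives
\begin{equation*}
 \chi_s(\tfrac\pi2) = \frac{\sqrt\pi\,\Gamma(s+\frac12)}
 {\Gamma(\frac{s+1}2)^2}, \qquad
 \chi_s'(\tfrac\pi2) = \frac{2\sqrt\pi\,\Gamma(s+\frac12)}
 {\Gamma(\frac s2)^2}.
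\end{equation*}
For a constant mode $u$, we put $a^0 := W(u,\varphi_s)$ and $b^0 :=
W(\varphi_{1-s},u)$, so that $(2s-1)u = a^0\varphi_{1-s} +
b^0\varphi_s$. We regard $a^0$ and $b^0$ as vectors indexed by the two
sides and by the components of $\widetilde\gamma$. Matching means that
the sum of the two sides has zero derivative at $y = \pi/2\ell$ and
that their difference vanishes there. For $s \ne \frac12$, this reads
\begin{equation}\label{eq.glue0}
 b^0 = \xi\, C(s)\, a^0,
\end{equation}
with $\xi = \ell^{2s-1}$. Here $C(s)$ is $-\chi'_{1-s}/\chi'_s$ on
sums and $-\chi_{1-s}/\chi_s$ on differences, evaluated at $\pi/2$. It
is holomorphic for $0 < \Re s < \frac32$, invertible for $s \notin
\RR$, negative definite for $\frac12 < s < 1$, and unitary for $\Re s
= \frac12$.

\subsection{Reduction to a finite matrix}
We now treat $\ell, t, s, \xi$ as independent. Let $\mathcal
P(\ell,t,s,\xi)$ be the boundary value problem for $u \in
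H^2(\widetilde K)$ that consists of $(\Delta_{\met_\ell} - \lambda)u =
0$, \eqref{eq.glue}, and \eqref{eq.glue0}. The sequences $a$ and $b$
lie in the $\ell^2$-spaces with weights $(1+\kappa)^{3/2}e^{-\kappa
y_0}$ and $(1+\kappa)^{3/2}e^{\kappa y_0}$. Multiplication by
$t^{|n|}$ is a compact map from the first space to the second one,
holomorphic for small $t$. Up to a weight and lower order terms, $b$
is $(\partial_y + |\partial_x|)u$. Hence $\mathcal P$ is a
$G$-equivariant Fredholm problem of index zero.

We apply the Lyapunov--Schmidt reduction at $(0,0,s_0)$ to all the
equations except \eqref{eq.glue0}, using invariant complements, and
then append \eqref{eq.glue0}. We obtain an equivariant square matrix
\begin{equation*}
 M(\ell,t,s,\xi),
\end{equation*}
admissible at $s_0$ and affine in $\xi$, whose kernel is isomorphic to
the space of solutions of $\mathcal P$. Put $F := \det M(\ell,t,s,0)$.
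Where $F \ne 0$, the remaining equations define a matrix $S(\ell,t,s)
: b^0 \mapsto a^0$. The product $FS$ is admissible, and
\begin{equation}\label{eq.S}
 \ker M(\ell,t,s,\xi) \simeq \ker(1 - \xi C(s)S(\ell,t,s)).
\end{equation}

\begin{lemma}\label{lem.flux}
If $\ell > 0$, $t = t(\ell)$, and $0 < \lambda \ne \frac14$, every
solution of $\mathcal P(\ell,t,s,2i)$ has $a^0 = b^0 = 0$.
\end{lemma}

\begin{proof}
Apply Green's formula to $u$ and $\bar u$. The non-constant modes
extend across the collar, so their contributions cancel. We get
$\operatorname{Im}\langle a^0, b^0\rangle = 0$ if $s$ is real and
$|a^0| = |b^0|$ if $\Re s = \frac12$. In both cases, $b^0 = 2iC(s)a^0$
forces $a^0 = 0$.
\end{proof}

\subsection{Constant eigenvalues}\label{ssec.constant}
In this subsection, $X_\ell$ may have a cusp. The positivity used
below appears in Wolpert's expansion of degenerating metrics in terms
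of Eisenstein series \cite{W1}.

\begin{proposition}\label{prop.constant}
No $\lambda > 0$ is an $L^2$-eigenvalue of $\widetilde X_\ell$ for all
small $\ell$.
\end{proposition}

\begin{proof}
Otherwise, choose real eigenfunctions $u_\ell$ of norm one in
$H^2(\widetilde K)$. By the Fredholm property, every sequence $\ell
\to 0$ has a subsequence along which they converge to a solution $u
\ne 0$ on $\widetilde Y$. This solution has $b^n = 0$ for $n \ne 0$
and is square integrable in the additional cusp. The Riccati equation
gives
\begin{equation*}
 m_n(\ell) - m_n(0) = \frac{\lambda\ell^2}{3 J_n(y_0)^2}
 \int_{y_0}^\infty J_n^2\, dy + o(\ell^2),
\end{equation*}
with $J_n$ taken at $\ell = 0$, and the error is uniform by Lemma
\ref{lem.summable}. Green's formula on $\widetilde K$ now yields
\begin{equation}\label{eq.green}
 q \sum W(u^0, u_\ell^0) = \ell^2 \mathcal B(u) + o(\ell^2).
\end{equation}
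Here $u^0$ and $u_\ell^0$ are the constant modes, the sum is over the
distinguished boundary circles, and $\mathcal B(u)$ is the derivative
of $\int(|\nabla u|^2 - \lambda u^2)dA$ with respect to $\ell^2$, the
constant modes being omitted beyond $y_0$.

We first arrange that $u^0 = 0$. If $\lambda < \frac14$, then $\xi \to
0$, so $b^0(u) = 0$. The left side of \eqref{eq.green} is then a
non-zero constant times $\xi(\langle Ca^0,a^0\rangle + o(1))$. Since
$\xi \gg \ell^2$, we get $a^0 = 0$. If $\lambda = \frac14$, the same
argument applies to the basis $\varphi_{1/2}$,
$\partial_s\varphi_s|_{s=1/2}$, with $\xi C$ replaced by $(1 +
o(1))/\log\ell$. If $\lambda > \frac14$, all limit solutions satisfy
$|a^0| = |b^0|$. Hence \eqref{eq.glue0} allows $a^0 \ne 0$ for only
finitely many $\xi$, and we choose a sequence on which $\ell^{2s-1}$
has another, fixed value.

Thus $\mathcal B(u) = 0$. By our normalization in Subsection
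\ref{ssec.opening}, the derivative of $\met_\ell$ with respect to
$\ell^2$ is $\psi\met + \mathcal L_v\met$, where the vector field $v$
extends over the punctures, is holomorphic near them, and vanishes at
them. Therefore $\psi \sim y^2/3$ in the distinguished cusps and $\psi
\to 0$ in the other one. The linearized curvature equation is $(\Delta
+ 2)\psi = 0$, so $\psi > 0$ by the minimum principle. The Lie
derivative does not contribute to $\mathcal B$, because $u$ is an
$L^2$-eigenfunction. Hence $\mathcal B(u) = -\lambda\int\psi u^2 < 0$,
a contradiction.
\end{proof}

\begin{corollary}\label{cor.constant}
Fix $\lambda > 0$ and a $G$-cover of a once-punctured surface of genus
at least two. The points of its Teichm\"uller space for which
$\lambda$ is an $L^2$-eigenvalue of the cover form a closed, nowhere
dense set.
\end{corollary}

\begin{proof}
Locally, this is the set where an analytic family of semi-Fredholm
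boundary problems is not injective. It is thus an analytic subset of a
connected manifold, and it is proper by Proposition
\ref{prop.constant}.
\end{proof}

\section{The response of a cusp}\label{sec.response}

From now on, $\gamma$ divides $\Sigma$ into two surfaces $\Sigma_1$
and $\Sigma_2$ {\em of genus at least two}, and $Y_i \in
\maT(\Sigma_i)$ has one cusp. In this section $\ell = 0$. We choose
the base point on $\gamma$ and put $G_i := \rho(\pi_1(\Sigma_i))$.
These two groups generate $G$.

\subsection{The response operator}
Let $\maF$ be the space of trigonometric polynomials on
$\widetilde\gamma$ and let $\Pi$ be the projection that removes the
constant modes. Let $\gamma_0 = \RR/q\ZZ$ be the base component and
let $\phi_n = e^{2\pi inx/q}$, supported on $\gamma_0$. For $\phi,
\phi'$ supported on $\gamma_0$ and $g \in G$, we define an invariant
symmetric tensor by
\begin{equation*}
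 [\phi, g, \phi'] := \sum_{h \in G}
 (h\phi \otimes hg\phi' + hg\phi' \otimes h\phi).
\end{equation*}

The {\em response operator} $R_i(s)$ maps $b$ to $a$ for the solutions
of $(\Delta - \lambda)u = 0$ on the truncated surface $\widetilde
Y_i$. It is symmetric for the bilinear Green pairing, which is the
integral over $\widetilde\gamma$ with a non-zero weight depending on
$|n|$ (and on $s$, if $n = 0$). We use this pairing to identify
operators, forms, and tensors. The entries of $R_i$ are the Fourier
coefficients of the resolvent kernel at the cusps, so we can use the
following classical facts \cite[Chapters 5--7]{Iw}.

The entries are meromorphic in $s \in \CC$. The poles with $\Re s \ge
\frac12$, $s \ne \frac12$, correspond to the $L^2$-eigenvalues. If $E$
is the eigenspace and $e$ maps an element of $E$ to its coefficients
$a$, the polar part is $c\,ee^{\mathsf T}/(s-s_0)$, with $c \ne 0$.
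Finally, write $Y_i = \Gamma\backslash\HH$, with $\Gamma_\infty$
generated by $P(z) = z+1$. For $\delta \in \Gamma \smallsetminus
\Gamma_\infty$, let $c_\delta$ be its lower left entry and put
\begin{equation*}
 L_\delta := \log c_\delta^2, \qquad x_\delta := \delta\infty, \qquad
 x'_\delta := \delta^{-1}\infty.
\end{equation*}
Up to a diagonal term, and up to a factor depending only on $|n|$,
$|n'|$, and $s$ in each entry, both meromorphic and independent of
$Y_i$, the tensor $R_i(s)$ is given for $\Re s > 1$ by
\begin{equation}\label{eq.kloosterman}
 \sum_\delta e^{-sL_\delta} \sum_{n,n'}
 f_s\Big(\!\pm\frac{4\pi^2nn'}{q^2c_\delta^2}\Big)\,
 e^{-2\pi i(nx_\delta + n'x'_\delta)/q}\,
 [\phi_n, \rho(\delta), \phi_{n'}].
\end{equation}
Here $f_s(w) = \sum_k w^k/(k!\,(2s)_k)$ is a normalized Bessel
function. The sum is over the non-trivial double cosets of
$\Gamma_\infty$ modulo inversion, which we call {\em arcs}. Only
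finitely many arcs have $L_\delta$ below a given bound.

\begin{lemma}\label{lem.rank}
Let $\Re s_0 \ge \frac12$, $s_0 \ne \frac12$, and let $D$ be the
constant term at $s_0$ of the Laurent expansion of $\Pi R_1\Pi$. For
$\phi,\phi'$ supported on $\gamma_0$, put $D_h(\phi,\phi') := D(\phi,
h\phi')$. Then $D_h = 0$ for $h \notin G_1$, and no non-trivial linear
combination of the $D_h$, $h \in G_1$, has finite rank.
\end{lemma}

\begin{proof}
If $h \notin G_1$, then $\gamma_0$ and $h\gamma_0$ belong to different
components of $\widetilde Y_1$. For $h \in G_1$, let $k_h(z,z')$ be
the series in the functions $J_n(y)\phi_n(x)J_{n'}(y')\phi_{n'}(x')$
defined by $D_h$, for $y$ and $y'$ large. It is the regular part of
the resolvent kernel between the two cusps, minus that of the cusp
cylinder when the cusps coincide, up to a function that is
real-analytic on all of $\HH\times\HH$. So $k_h$ extends
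real-analytically to the complement of the graphs $z = \delta z'$,
where $\delta \notin \Gamma_\infty$ and $\rho(\delta) = h$, and it has
a logarithmic singularity along each of them. Such $\delta$ exist for
every $h \in G_1$.

If a non-trivial combination had rank less than $N$, the corresponding
kernel $k$ would satisfy $\det(k(z_i,z'_j))_{i,j \le N} = 0$
identically, by analytic continuation. Choose $\Gamma$-inequivalent
points $z'_j$ and let $z_j \to \delta z'_j$, along a singular graph of
$k$. The diagonal entries tend to infinity and the others remain
bounded, which is a contradiction.
\end{proof}

\subsection{Arcs that spiral along a geodesic}
Let $(A,B)$ be one of the pairs in a standard system of generators of
$\Gamma$ based at the cusp. Together with the cusp, it fills a
subsurface of genus one, bounded by a geodesic $\beta$. (Here we need
genus at least two.) Let $\alpha$ be the closed geodesic of $A$ and
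let $l$ be its length. Remove from $\HH$ the lifts of $\alpha \cup
\beta$ and let $O$ be the component adjacent to $\infty$. After
inverting $B$ if necessary, the stabilizer $\Gamma_0$ of $O$ is freely
generated by $A$, $A' := B^{-1}AB$, and $P$.

Let $p_\pm$ and $p'_\pm$ be the attracting and repelling fixed points
of $A$ and $A'$, and put
\begin{equation*}
 \zeta(z) := \frac{z-p_-}{z-p_+}, \qquad
 \zeta'(z) := \frac{z-p'_-}{z-p'_+}, \qquad
 \omega := \zeta^{-1}\circ\zeta'.
\end{equation*}
Since $O$ and $BO$ lie on opposite sides of the axis of $A$, we have
$\zeta\circ B = -e^\sigma\zeta'$ with $\sigma$ real. In particular,
the affine map $\omega$ reverses the orientation of $\partial\HH$. For
the arcs $\delta_r := A^rB$, we obtain, with $\sigma_r := \sigma +
rl$,
\begin{equation}\label{eq.spiral}
\begin{gathered}
 c_{\delta_r}^2 = \frac{4\cosh^2(\sigma_r/2)}
 {|(p_+-p_-)(p'_+-p'_-)|}, \\
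 x_{\delta_r} = p_+ - \frac{p_+-p_-}{1+e^{\sigma_r}}, \qquad
 x'_{\delta_r} = p'_- + \frac{p'_+-p'_-}{1+e^{\sigma_r}}.
\end{gathered}
\end{equation}
The length of $\beta$ is unconstrained. Hence, as $Y_i$ varies and
modulo affine maps, the parameters $p_\pm$, $p'_\pm$, $l$, and the
translation length $\varpi$ of $P$ fill an open set. In particular,
the slope of $\omega$ is not constant.

\begin{lemma}\label{lem.unique}
If $u, u' \in \Gamma$ and $\omega(u'\infty) = u\infty$ on all of
$\maT(\Sigma_i)$, then $u\infty = A^k\infty$ and $u'\infty =
A'^k\infty$ for some $k \in \ZZ$.
\end{lemma}

\begin{proof}
A left earthquake along $\alpha\cup\beta$ that fixes $O$ does not
change $\omega$. It moves all the cusp points outside
$\Gamma_0\infty$ strictly, and in the same direction along
$\partial\HH$ (compare \cite{Ke}). Since $\omega$ reverses
orientation, we get $u,u' \in \Gamma_0$.

The identity is now rational in the above parameters, so it holds for
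generic values of all of them. Let $u_0$ and $u'_0$ be the initial
syllables of $u$ and $u'$ in $\langle A,A'\rangle$, possibly trivial.
As $\varpi \to \infty$, either $u\infty = u_0\infty$, or $u\infty =
u_0(N\varpi + O(1))$ with an integer $N \ne 0$. The same holds for
$u'$. In the limit, $\omega(u'_0\infty) = u_0\infty$. The position of
$\infty$ relative to the fixed points is free, so
\begin{equation*}
 \zeta(u_0z)/\zeta(z) = \zeta'(u'_0z)/\zeta'(z) \quad
 \text{for all } z.
\end{equation*}
If $u_0 \notin \langle A\rangle$, the left side has a pole at $p_-$.
The right side does not, since $p_-$ is not equivalent to $p'_\pm$
under $\langle A,A'\rangle$. Hence $u_0 = A^k$ and $u'_0 = A'^k$. As
$\omega A' = A\omega$, we may assume $k = 0$. If the two points were
not $\infty$, the slope of $\omega$ would be a fixed rational number
$N/N'$, which it is not.
\end{proof}

The twist by $\tau$ along $\alpha$ fixes $\Gamma_0$ and replaces
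$\sigma$ by $\sigma+\tau$. It is defined for complex $\tau$, and each
$c_\delta$ becomes a Laurent polynomial in $e^{\tau/2}$. Let
$\nu_r(\delta)$ be its order of vanishing at $\tau_r := -\sigma_r +
i\pi$. By \eqref{eq.spiral}, $\nu_r(\delta_r) = 1$.

\begin{lemma}\label{lem.gap}
For $Y_i$ outside a countable union of proper analytic sets, the
following holds. Given $C$, for all large $r$, the only arc with
$\nu_r(\delta) > 0$ and $L_\delta \le L_{\delta_r} + C$ is $\delta_r$.
\end{lemma}

\begin{proof}
Let $\delta$ be such an arc. Join $\infty$ to $\delta\infty$ by the
right-angled path that consists of segments on the lifts of $\alpha$
separating these points, of the common perpendiculars of consecutive
lifts, and of two perpendicular rays. The common perpendiculars have
lengths bounded below. The twist $\tau_r$ subtracts $\sigma_r$ from
the signed length of each segment and rotates by $\pi$ about its line.
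If all the new segments were longer than a suitable constant, their
perpendicular bisectors would be disjoint and nested. The endpoints of
the new path would then be distinct, whereas $c_\delta(\tau_r) = 0$
says that they coincide.

So one segment has signed length $\sigma_r + O(1)$. The projections of
$\infty$ and $\delta\infty$ onto its line are then at signed distance
$\sigma' = \sigma_r + O(1)$. If $d$ and $d'$ are the distances from
this line to the two horoballs, then $L_\delta = d + d' +
2\log\cosh(\sigma'/2)$, as in \eqref{eq.spiral}. Thus $d$ and $d'$ are
bounded. Consequently, our arc is $u^{-1}A^rBu'$, with $(u,u')$ in a
finite set independent of $r$.

The equation $c_\delta(\tau_r) = 0$ says that $\omega(u'\infty) =
u\infty$ at the twist $\tau_r$. This is a polynomial condition in
$e^\tau$. If a pair $(u,u')$ satisfies it for infinitely many $r$, it
satisfies it at $\tau = 0$. For $Y_i$ outside the stated exceptional
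set, it then holds on all of $\maT(\Sigma_i)$. Lemma \ref{lem.unique}
shows that the arc is $\delta_r$.
\end{proof}

\subsection{Algebraic relations}
Let $\Lambda \subset G_2$ be the set of the elements $\rho(A^rB)$, for
$r \in \ZZ$ and for all the pairs $(A,B)$ in a standard system of
generators of $\pi_1(\Sigma_2)$. It generates $G_2$. Let
\begin{equation*}
 U := \operatorname{span}\{\, [\phi_n, g, \phi_{n'}] \mid
 n, n' \in \ZZ,\ g \in \Lambda \,\}.
\end{equation*}
The following proposition is the main step. The use of derivations
attached to independent exponents goes back to Ostrowski's work on
Dirichlet series \cite{O}.

\begin{proposition}\label{prop.transcendence}
There is a countable set $\mathfrak S \subset \CC$ with the following
property. Let $s_0 \notin \mathfrak S$ and let $\maU \subset
\maT(\Sigma_2)$ be an open set on which $s_0$ is not a pole of $R_2$.
Let $\Phi$ be a polynomial in finitely many Taylor coefficients at
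$s_0$ of finitely many entries of a tensor. If $\Phi(R_2) = 0$ on
$\maU$, then $\Phi(R_2 + Z) = 0$ on $\maU$ for all $Z \in U$.
\end{proposition}

\begin{proof}
We may fix $\maU$ in a countable base, as well as bounds for $|n|$,
for the order of the derivatives, and for the degree of $\Phi$. Let
$v(s,Y)$ be the finite vector formed by the truncation of
\eqref{eq.kloosterman} and by its derivatives in $s$, continued
meromorphically. Let $U'$ be the space of such vectors with components
in $U$. We put the zeros and poles of the normalizing terms in
$\mathfrak S$. It then suffices to prove that, for $s$ outside a
discrete set, if $\Phi$ vanishes on $v(s,\maU)$, so do its derivatives
in the directions of $U'$. Iteration and Taylor's formula will give
the result.

Consider the vectors of monomials in $v(\cdot,Y)$, $Y \in \maU$, over
the field of meromorphic functions of $s$. Choose points $Y^{(1)},
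\ldots, Y^{(N)}$ that give a basis of their span. By Cramer's rule,
the annihilator of this span has a basis of polynomials whose
coefficients are polynomials in the $v(s,Y^{(k)})$. Outside a discrete
set of $s$, their specializations span all the polynomials of the
given degree that vanish at the points $v(s,Y^{(k)})$. We may thus
assume that $\Phi$ belongs to this basis. By continuity and
meromorphic continuation, it suffices to treat $\Re s$ large and $Y$
in a dense subset of $\maU$.

Let $\mathcal Q$ be the $\QQ$-span of the numbers $L_\delta(Y^{(k)})$.
Choose $Y$ so that, for each pair $(A,B)$, Lemma \ref{lem.gap} holds
and the slope of $\omega$ is irrational. Require also that a rational
combination of the functions $L_\delta$ take a value in $\mathcal Q$
at $Y$ only if it is constant on $\maT(\Sigma_2)$. We have excluded
only countably many proper analytic sets.

We have $v = \sum_\delta v_\delta(s)e^{-sL_\delta(Y)}$, where the
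$v_\delta$ are bounded and holomorphic for $|\arg s| < 3\pi/4$, $|s| >
1$. The coefficients of $\Phi$ are series of the same kind, with
exponents in $\mathcal Q$. The identity $\Phi(v) = 0$ holds
coefficient by coefficient. Indeed, its first non-zero coefficient
would decay exponentially on the real axis while being bounded in a
sector of opening greater than $\pi$, contrary to the
Phragm\'en--Lindel\"of principle.

Fix $(A,B)$. A constant product of powers of the $c_\delta^2$ has
order zero at $\tau_r$. By the choice of $Y$, there is therefore a
$\QQ$-linear functional $\theta_r$ that vanishes on $\mathcal Q$ and
satisfies $\theta_r(L_\delta(Y)) = \nu_r(\delta)$. Multiplying the
coefficient of $e^{-s\mu}$ by $\theta_r(\mu)$ is a derivation of our
ring of formal series. Applying it to $\Phi(v) = 0$, we obtain
\begin{equation}\label{eq.derivation}
 d\Phi(v) \cdot \sum_\delta \nu_r(\delta)\, v_\delta(s)\,
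 e^{-sL_\delta(Y)} = 0.
\end{equation}
Let $U'' \subset U'$ be the part of $U'$ that comes from $(A,B)$.
Suppose that the restriction of $d\Phi(v)$ to $U''$ is not zero, and
let $w(s)$ be its first non-zero coefficient. We have $v_{\delta_r}(s)
\in U''$. By Lemma \ref{lem.gap}, the gap between $L_{\delta_r}$ and
the other exponents in the sum \eqref{eq.derivation} tends to
infinity. It follows that $w(s)\cdot v_{\delta_r}(s) = 0$ for all
large $r$.

As $s \to +\infty$, the vector $v_{\delta_r}(s)$ tends to the one with
components
\begin{equation*}
 (-L_{\delta_r})^k \sum_{n,n'}
 e^{-2\pi i(nx_{\delta_r} + n'x'_{\delta_r})/q}\,
 [\phi_n, \rho(\delta_r), \phi_{n'}], \qquad k = 0, 1, \ldots
\end{equation*}
Restrict $r$ to an arithmetic progression on which $\rho(\delta_r)$ is
constant. By \eqref{eq.spiral}, the exponentials are non-zero
constants times exponentials in $z_r = 1/(1+e^{\sigma_r})$. Their
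frequencies are distinct, because the slope of $\omega$ is irrational.
Also $L_{\delta_r} \sim -\log z_r$. Hence the scalar sequences indexed
by $(k,n,n')$ are linearly independent on every tail of the
progression. So finitely many of the limit vectors, with $r$ large,
span $U''$. The same is true of the $v_{\delta_r}(s)$ for large $s$,
and thus $w = 0$. This contradiction shows that $d\Phi(v)$ vanishes on
$U''$. These subspaces span $U'$.
\end{proof}

\subsection{Prescribing the effective perturbation}
The space $U$ involves only $G_2$. The other half of the surface
supplies the rest of $G$. The rank condition of Lemma \ref{lem.rank}
plays here a role similar to that of Wendl's condition in \cite{MS}.

\begin{lemma}\label{lem.prescribe}
Let $D$ be as in Lemma \ref{lem.rank}, let $e^{\mathsf T} : \maF \to
E$ be an equivariant surjection onto a finite-dimensional module, and
let $Q_0 \in E\otimes E$ be symmetric and invariant. There are
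$Z_\eps$, $\eps > 0$, in a finite-dimensional subspace of $U$, such
that $Z_\eps \to 0$ as $\eps \to 0$ and
\begin{equation*}
 Q(Z_\eps) = \eps Q_0, \qquad \text{where } \quad
 Q(Z) := e^{\mathsf T}Z(1-DZ)^{-1}e.
\end{equation*}
\end{lemma}

\begin{proof}
Consider finitely many complex quadratic forms, no non-trivial
combination of which has finite rank. We claim that the map $\mathbf
q$ that they define is surjective on each affine subspace of finite
codimension. (This is an easy case of the universality of \cite{KZ}.)
Choose $z_0$ in that subspace. Choose successively $z_1, z_2, \ldots$
in its direction, each orthogonal to the preceding vectors for all the
forms, so that the $\mathbf q(z_k)$, $k \ge 1$, form a basis. This is
possible because the values of $\mathbf q$ on any subspace of finite
codimension span the target. Then $\mathbf q(z_0 + \sum c_kz_k) =
\mathbf q(z_0) + \sum c_k^2\mathbf q(z_k)$, which proves the claim.

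By Lemma \ref{lem.rank}, we can therefore find finitely many functions
on $\gamma_0$ with arbitrarily prescribed pairings $D_h$, $h \in G_1$,
subject only to $D_h(\phi,\phi') = D_{h^{-1}}(\phi',\phi)$. Their
images under $e^{\mathsf T}$ can be prescribed at the same time,
within the image of the functions on $\gamma_0$.

The tensor $Q_0$ is a finite sum of terms $e^{\mathsf T}[\phi,g,\phi']
e$, with $g \in G$. Since $G$ is finite and is generated by $\Lambda$
and $G_1$, we can write $g = g_1h_1g_2\cdots h_{k-1}g_k$, with $g_i
\in \Lambda$ and $h_i \in G_1$. For each term, choose functions
$\psi_i, \psi'_i$, $1 \le i \le k$, such that
\begin{equation*}
 e^{\mathsf T}\psi_1 = e^{\mathsf T}\phi, \qquad
 e^{\mathsf T}\psi'_k = e^{\mathsf T}\phi', \qquad
 D_{h_i}(\psi'_i,\psi_{i+1}) = 1.
\end{equation*}
Require all the other images and pairings to vanish, including those
between different terms, except for the transposes of the above. Let
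$Z_\eps$ be the sum, over all terms, of $\eps^{1/k}\sum_i
[\psi_i,g_i,\psi'_i]$. The Neumann series for $Q(Z_\eps)$ terminates.
The only products that survive run through a whole chain, in one
direction or the other, and they give $\eps\, e^{\mathsf
T}[\phi,g,\phi']e$.
\end{proof}

\subsection{The limit problem}

\begin{proposition}\label{prop.limit}
There is a pair $(Y_1,Y_2)$ with the following properties.
\begin{enumerate}
\item If $s_0(1-s_0) > 0$ is an $L^2$-eigenvalue of $\widetilde Y$,
then $s_0 \ne \frac12$, and the space of solutions of $\mathcal
P(0,t,s,0)$ is not degenerate for small $t \ne 0$ and $s$ near $s_0$.
\item For a dense set of non-real $s$ with $\frac12 < \Re s < 1$, the
matrix $C(s)S(0,t,s)$ has no degenerate eigenspace for small $t \ne
0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T$ multiply the $n$th mode by $t^{|n|}$, for all $n \in \ZZ$.
Eliminating the second side leaves the tensor $Z = TR_2T$ as a
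boundary condition for the first one.

(1) By Corollary \ref{cor.constant}, for $Y_1$ in a residual set, all
the positive $L^2$-eigenvalues of $\widetilde Y_1$ have $s_0 \notin
\mathfrak S\cup\{\frac12\}$. Fix such $Y_1$ and $s_0$, and let $E$ be
the complex eigenspace. Let $Y_2$ range over the open dense set where
$s_0$ is not a pole of $R_2$. Write
\begin{equation*}
 \Pi R_1(s)\Pi = c\,ee^{\mathsf T}/(s-s_0) + D(s),
\end{equation*}
where $e$ now records only the non-constant modes. The map $e$ is
injective: a function of $y$ alone that is invariant under a
non-elementary Fuchsian group is constant, and $\lambda \ne 0$. The
solutions of $\mathcal P(0,t,s,0)$ correspond to the kernel of
\begin{equation*}
 N(s,Z) := s - s_0 - c\,e^{\mathsf T}Z(1-D(s)Z)^{-1}e
 \ \in \operatorname{End}(E).
\end{equation*}

Let $Q_0$ act by distinct scalars on the summands of an orthogonal
decomposition of the real eigenspace into irreducible modules. Take
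$Z_\eps$ from Lemma \ref{lem.prescribe}. Then $N(s,Z_\eps) =
(s-s_0)(1+o(1)) - c\eps Q_0$. For small $\eps$, each kernel of this
matrix projects injectively and equivariantly to an eigenspace of
$Q_0$, so it is not degenerate. Fix such an $\eps$. Choose a
polynomial $f$ that vanishes on the matrices with degenerate kernel,
but at none of the finitely many singular matrices $N(s,Z_\eps)$. Put
\begin{equation*}
 \Psi(Z) := \prod_{\det N(s_k,Z) = 0} f(N(s_k,Z)),
\end{equation*}
the zeros near $s_0$ being counted with multiplicity. This function is
holomorphic for $\Pi Z\Pi$ in a small ball, and $\Psi(Z_\eps) \ne 0$.
It is a polynomial in contour integrals around $s_0$. Evaluating these
by residues, we see that each Taylor coefficient in $t$ of
$\Psi(TR_2T)$ is a polynomial of the kind considered in Proposition
\ref{prop.transcendence}.

Suppose that all these coefficients vanish on an open set of $Y_2$.
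Choose a subspace $U_0 \subset U$, spanned by finitely many tensors
$[\phi_n,g,\phi_{n'}]$, that contains $Z_\eps$. By Proposition
\ref{prop.transcendence}, $\Psi(T(R_2+Z)T) = 0$ for $Z \in U_0$ and
small $t$. For $t \ne 0$, the map $Z \mapsto TZT$ is an automorphism
of $U_0$. So the holomorphic function $\Psi(TR_2T+Z)$ of $(t,Z)$
vanishes identically. At $t = 0$ this contradicts $\Psi(Z_\eps) \ne
0$. Thus $\Psi(TR_2T) \not\equiv 0$ for an open dense set of $Y_2$.
This proves (1) for the countably many eigenvalues of $\widetilde
Y_1$, and for $Y_2$ in a residual set.

(2) Fix a non-real $s \notin \mathfrak S$ in the strip. It is never a
pole. Let $E$ be the space of constant modes on both sides, put $D =
\Pi R_1\Pi$, and put $e(b_1^0,b_2^0) = \Pi R_1b_1^0 + b_2^0$. This map
is injective for the same reason as before. Solving \eqref{eq.glue}
gives
\begin{equation*}
 S(0,t,s) = S_1 + Q(TR_2T),
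\end{equation*}
where $S_1$ is the constant mode block of $R_1$. The matrix $C(s)$ is
a non-zero scalar on sums and on differences. We can therefore choose
$Q_0$ so that $C(s)Q_0$ acts by distinct scalars on the real
irreducible summands of $E$. Let $f$ be a homogeneous polynomial that
vanishes on the matrices with a degenerate eigenspace, but not at
$C(s)Q_0$. Put $\Psi(Z) := f(C(s)(S_1+Q(Z)))$.

At $t = 0$, the tensor $TR_2T$ is the constant mode block $Z_0$ of
$R_2$. Since $DZ_0 = Z_0D = 0$, we have $Q(Z_0+Z_\eps) = Q(Z_0) + \eps
Q_0$. Hence $\Psi(Z_0+Z_\eps)$ is a non-zero polynomial in $\eps$. As
in (1), it follows that $\Psi(TR_2T) \not\equiv 0$ for an open dense
set of $Y_2$. We apply this to a countable dense set of values of $s$.

The pairs for which one of these conclusions fails form a Souslin set,
which thus has the Baire property. By the Kuratowski--Ulam theorem, it
is meagre. The same holds for the eigenvalues of $\widetilde Y_2$,
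after exchanging the two sides. Any pair outside both sets has the
stated properties.
\end{proof}

\section{Applications and extensions}\label{sec.applications}

\subsection{Generic irreducibility}
We can now return to closed surfaces.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Fix $\rho$, choose $(Y_1,Y_2)$ as in Proposition \ref{prop.limit}, and
form the family $X_\ell$. We first show that some $\widetilde X_\ell$
has $G$-simple spectrum. Otherwise, Lemma \ref{lem.dichotomy} gives an
analytic branch $\lambda(\ell)$ with degenerate eigenspace. It is
positive, since $\widetilde X_\ell$ is connected. It is not constant,
by Proposition \ref{prop.constant}, and it has a limit, by Lemma
\ref{lem.limit}. Let $s(\ell) \to s_0$ be the corresponding parameter
and put $\xi(\ell) = \ell^{2s(\ell)-1}$. Whenever $s(\ell) \ne
\frac12$, the kernel of $M(\ell,t(\ell),s(\ell),\xi(\ell))$ is
degenerate.

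{\em The germ $s(\ell)$ is tame.} By Proposition \ref{prop.limit}(2),
there is a point $(0,t,s)$ near $(0,0,s_0)$ at which $F \ne 0$ and
$CS$ has no degenerate eigenspace. Choose a polynomial $f$ that
vanishes on the matrices with a degenerate eigenspace, but not at this
one. The function
\begin{equation*}
 H_0 := F^{1+\deg f}f(CS)
\end{equation*}
is admissible and not zero. By \eqref{eq.S} and continuity, it
vanishes along the branch. Lemma \ref{lem.tame} shows that
$\lambda(\ell)$ is tame. So $\lambda(\ell) \ne \frac14$ for small
$\ell$, and $s(\ell)$ is analytic. It follows that $s(\ell)$, as well
as every admissible function evaluated along the branch, is tame.

{\em The germ $\xi(\ell)$ is tame.} We claim that there is $\xi_*$
such that the kernel of $M(\ell,t(\ell),s(\ell),\xi_*)$ is not
degenerate for small $\ell$.

Suppose first that $s_0(1-s_0)$ is a positive $L^2$-eigenvalue of
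$\widetilde Y$, and take $\xi_* = 0$. The function $F(0,0,\cdot)$ has
an isolated zero at $s_0$. Form the product of the values
$f(M(\ell,t,s_k,0))$ over the nearby zeros $s_k$ of $F$, where $f$ now
vanishes on the matrices with degenerate kernel. By Proposition
\ref{prop.limit}(1), we can choose $f$ so that this admissible
function of $(\ell,t)$ is not zero. By Lemma \ref{lem.tame}(1), it
does not vanish at $(\ell,t(\ell))$ for small $\ell$.

In all the other cases, take $\xi_* = 2i$. By Lemma \ref{lem.flux},
any solution has vanishing constant modes. If non-zero solutions
existed for a sequence $\ell \to 0$, their limit would be a non-zero
cusp form on $\widetilde Y$ with eigenvalue $s_0(1-s_0)$. This is
excluded, so the claim holds.

There is thus a polynomial $f$, vanishing on the matrices with
degenerate kernel, such that $f(M(\ell,t(\ell),s(\ell),\xi))$ is a
non-zero polynomial in $\xi$. Its coefficients are tame and
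$\xi(\ell)$ is one of its roots. Hence $\xi(\ell)$ is tame.

{\em The contradiction.} The germ $s(\ell)-s_0$ is tame, non-zero, and
tends to $0$. By Lemma \ref{lem.tame}(1), $(s(\ell)-s_0)\log\ell \to
0$, and so $\xi(\ell) \sim \ell^{2s_0-1}$. The same lemma shows that
$2s_0-1$ is rational. Then
\begin{equation*}
 \frac{\ell^{1-2s_0}\xi(\ell)-1}{s(\ell)-s_0} \sim 2\log\ell
\end{equation*}
is tame, which contradicts that lemma.

We have found $X_* \in \maT(\Sigma)$ whose cover has $G$-simple
spectrum. Each line through $X_*$ in Fenchel--Nielsen coordinates is
covered by intervals on which it is represented by an analytic family
of metrics. By Lemma \ref{lem.dichotomy}, applied successively to
these intervals, $G$-simplicity fails at only countably many points of
the line. The irreducibility of the eigenspace of the $k$th eigenvalue
is an open condition, so the exceptional set is a countable union of
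closed sets. It has measure zero by Fubini's theorem, and hence it is
meagre. Finally, $\Sigma$ has only countably many finite covers.
\end{proof}

\subsection{Twisted Laplacians and Sunada's theorem}
Let $X \notin \mathcal E$. For an irreducible complex representation
$\alpha$ of $\pi_1(\Sigma)$ with finite image, let $\Delta_\alpha$ be
the Laplacian on the associated flat bundle over $X$.

\begin{corollary}\label{cor.twisted}
Every eigenvalue of $\Delta_\alpha$ is simple, unless $\alpha$ is
quaternionic, in which case every eigenvalue is double. The operators
$\Delta_\alpha$ and $\Delta_{\alpha'}$ have a common eigenvalue if,
and only if, $\alpha'$ is isomorphic to $\alpha$ or to $\bar\alpha$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm.main} to a finite quotient through which both
representations factor. The complexification of an irreducible real
module is $\alpha$, $\alpha\oplus\bar\alpha$, or $\alpha\oplus\alpha$,
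according as $\alpha$ is of real, complex, or quaternionic type.
\end{proof}

The next corollary is the constant curvature counterpart of Pesce's
generic converse \cite{P} to Sunada's theorem \cite{S}.

\begin{corollary}
Two finite covers of $X$ are isospectral if, and only if, the
associated permutation representations of $\pi_1(\Sigma)$ are linearly
equivalent.
\end{corollary}

\begin{proof}
The spectrum of a cover is the union of the spectra of the
$\Delta_\alpha$, each repeated as often as $\alpha$ occurs in the
permutation representation. This representation is real, so $\alpha$
and $\bar\alpha$ occur equally often. By Corollary \ref{cor.twisted},
the multiplicity of any one eigenvalue of $\Delta_\alpha$ determines
this number.
\end{proof}

\subsection{The case of low genus}
The assumption on the genus was used to find a curve with genus at
least two on both sides. A once-punctured torus always has an
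involution that fixes its cusp, and Lemma \ref{lem.unique} fails for
it. In genus two, the hyperelliptic involution $\iota$ makes
$\Delta_\alpha$ and $\Delta_{\iota^*\alpha}$ isospectral, which any
statement must take into account. We expect Theorem \ref{thm.main} to
hold in genus three, but we have not proved this.

\end{document}
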